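\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bk}{\mathbf k}
\newcommand{\bt}{\mathbf t}
\DeclareMathOperator{\dist}{dist}

\title[No Hairs in Any Codimension]{Local Entropy and the No Hair Conjecture for Curve Shortening Flow in Any Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the limit of a curve shortening flow of closed immersed curves in $\R^n$ at its first singular time has no hairs. This was previously known for plane curves. We also prove unique continuation through the singular points: two limit curves which share an arc coincide. The proof separates a singularity of higher multiplicity into sheets, each with local entropy close to one, and carries Carleman estimates across the folds which join them.
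\end{abstract}

\maketitle

\section{Introduction}
Let $\gamma\colon S^1\times[0,T)\to\R^n$, $n\geq2$, be a smooth family of closed immersed curves moving by curve shortening flow,
\[\partial_t\gamma=\gamma_{ss},\]
where $s$ is arclength. As $t\to T$ the curves either shrink to a point or converge to a \emph{limit curve} $\gamma_T$ made of finitely many analytic arcs (Proposition \ref{P:limit}). We parametrize $\gamma_T$ by arclength, as a periodic map on $\R$. It has a \emph{hair} at $s_0$ if
\[\gamma_T(s_0+s)=\gamma_T(s_0-s)\quad\text{for all small }s.\]
A hair has length but bounds no area, so a weak continuation of the flow could lose it instantly. The following is the first of three major conjectures on this flow listed by Ilmanen.

\begin{conjecture}{(No Hair Conjecture, see \cite{I})}
Curve shortening flow in $\R^n$ does not form hairs.
\end{conjecture}

For primitive plane curves at the first singular time, this was proved very recently in \cite{NH}. We prove it at the first singular time in every dimension, with no assumption on the initial curve.

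\begin{theorem}\label{T:main}
The limit curve of a curve shortening flow of closed immersed curves in $\R^n$ has no hairs.
\end{theorem}

The same argument shows that a limit curve is determined by any of its arcs, although it is not analytic at its singular points.

\begin{theorem}\label{T:uc}
Let $\gamma,\tilde\gamma$ be two such flows on $[0,T)$, neither shrinking to a point. If $\gamma_T=\tilde\gamma_T$ on an interval, then $\gamma_T=\tilde\gamma_T$ on $\R$.
\end{theorem}

Altschuler-Grayson \cite{AG} continue the flow past $T$ by using \emph{ramps}. These are the periodic flows in $\R^{n+1}$ starting from $(\gamma(\theta,0),\epsilon\theta)$, and they are smooth for all time. Let $L_\epsilon(t)$ be the length of one period.

\begin{corollary}\label{C:main}
Suppose $\gamma$ does not shrink to a point. Then:
\begin{enumerate}
\item $\gamma_T$ covers, one or more times, a closed curve which is injective outside a countable set. In particular its image is not an arc or a tree.
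\item No length is lost at time $T$: $\lim_{t\downarrow T}\liminf_{\epsilon\to0}L_\epsilon(t)$ is the length of $\gamma_T$.
\end{enumerate}
\end{corollary}

We make no claim about later singular times of weak flows.

\subsection*{Curve Shortening Flow and Singularities}
Embedded plane curves shrink to round points, by Gage-Hamilton \cite{GH} and Grayson \cite{G1}. Immersed curves can form cusps, and their limit curves were studied by Angenent \cite{A2}. The question of hairs is behind Grayson's conjecture \cite{G2} that a balanced figure eight shrinks to a point, which is settled in \cite{NH}.

In higher codimension, Altschuler \cite{Al} showed that singularities are asymptotically planar, and found grim reapers along suitable blow up sequences. Q. Sun \cite{Q1,Q2} proved that a curve with a one-to-one convex projection cannot collapse to a segment, and in fact shrinks to a round point. The basic difficulty for $n\geq3$ is that the difference of two branches solves a coupled system, so its zeros cannot be counted by Sturm's theorem.

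\subsection*{Multiplicity and Local Entropy}
We take the notion of local entropy from A. Sun's study \cite{S} of singularities of higher multiplicity for surfaces. He regards the flow as a union of layers joined by small uncontrolled necks and works on one layer at a time. To keep the necks out of the estimates he uses local entropy, which is the entropy of Colding-Minicozzi \cite{CM} with restricted centers and scales.

The tangent flow at the end of a hair would be a line of even multiplicity. Each layer by itself has local entropy close to one, so it stays analytic until a fold reaches it. The necks could be ignored in \cite{S}. Here we must also pass information through them.

\subsection*{Ideas of the Proof}
Near a singular point the curve is a zigzag of almost parallel sheets joined by grim reaper tips. If two sheets agree at time $T$, they are within $e^{-c/(T-t)}$ of each other at time $t$. We follow both branches into the zigzag and show that they stay exponentially close past each tip. For a hair the branches eventually meet with opposite tangents, which is a contradiction.

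Crossing a tip of speed $\lambda$ over a distance $h$ costs a factor $e^{C\lambda h}$. We can afford this for the average speed, but we have no pointwise bound for the speed. However, the speed is governed by the width of the fold, which is analytic. This yields time intervals on which speed and acceleration are controlled, at the expense of powers of $\log\frac1{T-t}$. A backward uniqueness estimate on the sheets recovers this loss before each crossing.

\subsection*{Organization of the Paper}
Section \ref{S:pre} collects known facts. In Section \ref{S:sheets} we decompose a singularity into sheets, and in Section \ref{S:tips} we describe the tips. In Section \ref{S:steady} we find intervals on which a tip moves steadily. Section \ref{S:carleman} contains the Carleman estimates. In Section \ref{S:proof} we prove the results stated above.

\section{Preliminary}\label{S:pre}

\subsection{Jacobi Fields}
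Let $\bt$ be the unit tangent, $\bk$ the curvature vector, $k=|\bk|$, and $\nabla$ the normal connection. A \emph{Jacobi field} is a normal field with $\nabla_tV=\nabla_s^2V+\langle V,\bk\rangle\bk$. Examples are $\bk$ and the normal part $e^\perp$ of a constant vector. We have $|V|_t\leq|V|_{ss}+k^2|V|$ weakly, and $\partial_t\,ds=-k^2ds$. So if $\phi\geq0$ is locally a function of $t$ and a coordinate $x$, then
\begin{equation}\label{E:L1}
\frac d{dt}\int|V|\phi\,ds\leq\int|V|\big(\phi_t+|\phi_{xx}|+2k|\phi_x|\big)\,ds.
\end{equation}
In particular the \emph{mass} $\|V\|_1=\int|V|\,ds$ is nonincreasing, and so is the total curvature. Hence the area swept out between times $t$ and $t'$ is at most $C|t-t'|$, and the length in a ball of radius $r$ is at most $Cr$.

\subsection{Critical Points}
Let $f$ be a nonconstant solution of $f_t=f_{ss}$, such as $\langle\gamma,e\rangle$ or $|\gamma|^2+2t$. By Angenent \cite{A1}, the number of critical points of $f$ is finite after the initial time, is nonincreasing, and drops whenever one is degenerate. So near $T$ they are all nondegenerate, the local maxima strictly decrease, and the local minima strictly increase. This gives the following.

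\begin{lemma}\label{L:sturm}
If $f\to0$ uniformly on a family of arcs as $t\to T$, then for $t$ near $T$ the local maxima of $f$ on these arcs are positive and the local minima are negative.
\end{lemma}

By Milnor \cite{M}, the total curvature of an arc is $\pi$ times the average, over unit vectors $e$, of the number of critical points of $\langle\gamma,e\rangle$.

\subsection{Graphs and Analyticity}
Write points as $(x,y)\in\R\times\R^{n-1}$. A graph satisfies $y_t=ay_{xx}$ with $a=(1+|y_x|^2)^{-1}$. Suppose its slope is bounded on $[-r,r]\times[t-r^2,t]$. Then all scale invariant interior estimates hold. Moreover $y(\cdot,t)-y(0,t)$ extends holomorphically to the disc of radius $cr$, where it is bounded by $r$ (see \cite{F}). The difference $w$ of two such graphs satisfies
\begin{equation}\label{E:w}
w_t=aw_{xx}+Bw_x,\qquad r|B|+r^2|B_x|\leq C
\end{equation}
in the interior. We use two classical facts about a holomorphic function $P$.
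\begin{enumerate}
\item[(H1)] If $|P|\leq1$ on a disc centered on $\R$, and $|P|\leq e^{-A}$ on a real subinterval of comparable size, then $|P|\leq e^{-cA}$ on the concentric disc of half the radius.
\item[(H2)] If $|P|\leq1$ on a real interval of length $h$, and $|P|\leq e^M$ with $M\geq1$ on the concentric disc of radius $5h$, then $|P|\leq C$ within distance $h/M^2$ of the interval.
\end{enumerate}
The first is the two constants theorem. The second is the Bernstein-Walsh inequality, applied to the Taylor polynomial of degree $\lceil M\rceil$.

\section{Local Entropy and Sheets}\label{S:sheets}

\begin{definition}[\cite{S}]
The \emph{local entropy} of an arc $\Gamma$, with centers in $U$ and scales in $I$, is
\[\lambda^I_U(\Gamma)=\sup_{p\in U,\ \sigma\in I}\frac1{\sqrt{4\pi\sigma}}\int_\Gamma e^{-\frac{|X-p|^2}{4\sigma}}\,ds.\]
\end{definition}

The next lemma concerns one layer, however many others pass nearby.

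\begin{lemma}\label{L:sheet}
For each $\eta>0$ there is $\delta>0$ as follows. Let $\Gamma_t$, $0\leq t\leq t_1\leq\delta$, be continuously varying subarcs of a flow, with endpoints outside $B_3$. If $\Gamma_0\cap B_3$ is a graph with $C^1$ norm at most $\delta$, then each $\Gamma_t\cap B_2$ is a graph with $C^1$ norm at most $\eta$.
\end{lemma}

\begin{proof}
Let $\delta\to0$. Huisken's monotonicity formula \cite{H}, localized to $B_3$, gives
\[\lambda_{B_{5/2}}^{(0,\delta]}(\Gamma_t\cap B_{11/4})\leq\lambda^{(t,t+\delta]}_{B_{5/2}}(\Gamma_0\cap B_3)+o(1)\leq1+o(1).\]
White's theorem \cite{W} says that Gaussian density ratios close to one bound the curvature. So $k\leq o(1)/\sqrt t$ near $B_2$. Monotonicity also shows that $\Gamma_t$ lies within $C\sqrt t$ of $\Gamma_0$ there. Thus a blow up at time $t$ and scale $\sqrt t$ is a static line which agrees with the limit of $\Gamma_0$, and it is horizontal. So $\Gamma_t$ consists of graphs with small $C^1$ norm, and by continuity there is just one.
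\end{proof}

From now on the length $L(t)$ has a positive limit. Otherwise the flow shrinks to a point.

\begin{proposition}\label{P:limit}
The maps $\gamma(\cdot,t)$ converge uniformly to a curve $\gamma_T$ of length $\lim L(t)$ and finite total curvature. Outside finitely many values of the arclength parameter in each period, the convergence is smooth and $\gamma_T$ is analytic.
\end{proposition}

\begin{proof}
For $t<t'$ near $T$, put $r=\sqrt{t'-t}$ and $\delta=L(t)-L(t')$. A parameter arc of length $\delta+r$ at time $t$ has length at least $r$ at time $t'$. By the area bound one of its points moves at most $Cr$, so all move at most $C(\delta+r)$. This gives uniform convergence. The unit tangents are bounded in $BV$, so they converge in $L^1$.

Along a sequence of times the measures $k\,ds$ converge. Near any point which is not an atom of definite size, the curves at these times are graphs of small slope. Lemma \ref{L:sheet} keeps them graphical up to $T$, and the interior estimates apply.
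\end{proof}

Fix a parameter value $s_0$, and translate so that $T=0$ and $\gamma_T(s_0)=0$. In the rest of this section and the next, $o(1)$ refers to $t\to0$.

\begin{proposition}\label{P:zigzag}
Let the $x$-axis be a one-sided tangent line of $\gamma_T$ at $s_0$. There are $q\geq0$ and a parameter arc $I$, converging to a neighbourhood of $s_0$ in $\gamma_T$, such that for $t$ near $0$:
\begin{enumerate}
\item The function $x$ has exactly $q$ critical points on $I$, called \emph{tips}. They are nondegenerate, with positive maxima and negative minima. Their values $\xi_j(t)$ tend to $0$, and $|\xi_j|/\sqrt{|t|}\to\infty$.
\item The tips divide $I$ into $q+1$ \emph{sheets}. Each crosses $\{x=0\}$ at distance $o(\sqrt{|t|})$ from the origin, with slope $o(1)$.
\item The arc between consecutive crossings, called a \emph{fold}, has total curvature $\pi+o(1)$. The two remaining end pieces have slope at most $1/10$.
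\end{enumerate}
\end{proposition}

The use of the distance function below parallels \cite{CSSZ}. The convergence at almost every time is an argument of White, see \cite[Section 2]{Q2}.

\begin{proof}
Choose $I$ so that, on a slightly larger arc, $\gamma_T$ is regular except at $s_0$ and has total curvature less than a small $\delta$ on each side of $s_0$. Then $|\gamma_T|$ has no other critical point there. By Lemma \ref{L:sturm} for $|\gamma|^2+2t$, the function $|\gamma|^2$ has a fixed number $q+1$ of local minima on $I$, all in $B_{\sqrt{2|t|}}$. They are separated by local maxima which decrease to $0$. For now, call the arcs between consecutive minima folds.

{\bf Step 1: Blow up.} Rescale parabolically by $1/r$, with $r\to0$. By localized monotonicity, along a subsequence, $\bk+X^\perp/(2|t|)\to0$ in $L^2_{loc}$ for almost every $t<0$. At such times the arc through each minimum subconverges in $C^1_{loc}$ to a self-shrinking curve. Such a curve is planar, and is either bounded or a line through the origin \cite{AL}. A bounded limit would make the whole curve collapse, because the length in balls is bounded. So the limits are lines, and the rescaled maxima tend to infinity. By Lemma \ref{L:sheet}, each of the $q+1$ arcs converges smoothly to a static line for $t<0$.

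{\bf Step 2: The folds.} Let $t_r=o(r^2)$ be the time when the maximum of $|\gamma|$ on a given fold equals $2r$. Near radius $r$, both legs of the fold converge smoothly after rescaling, up to time $t_r$, by Lemma \ref{L:sheet}.

At time $t_r$ the part of the fold outside $B_r$ is connected. By monotonicity it lies within $o(r)$ of the limit lines, so it lies near a single ray. In particular both legs converge to this ray. For almost every $e$, the function $\langle\gamma,e\rangle$ eventually has one sign on this part, so it has at most one critical point there by Lemma \ref{L:sturm}. These counts are dominated by the counts at a fixed time. So by Milnor's formula this part has total curvature at most $\pi+o(1)$.

Now apply \eqref{E:L1} to $\bk$, with a cutoff along the two legs near radius $r$. The total curvature of the rest of the curve increases by at most $o(1)$ between times $-r^2$ and $t_r$. That of the whole curve changes by $o(1)$, since it converges. Hence the fold had total curvature at most $\pi+o(1)$ already at time $-r^2$. Its end tangents are almost opposite, so equality holds.

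{\bf Step 3: The axis.} Apply the last argument to an end piece, with $0$ in place of $t_r$. Its total curvature is at most $\delta+o(1)$. Since $\delta$ can be made small by shrinking $I$, the first limit line is the $x$-axis. By Step 2 so are the others.

A spherical path of length $\pi+o(1)$ between almost antipodal points is close to a half great circle. So on a fold which leaves in the direction $e_1$,
\begin{equation}\label{E:convex}
\bt=\cos\vartheta\,e_1+\sin\vartheta\,e'+o(1),
\end{equation}
where $e'=e'(t)\perp e_1$ and $\vartheta$ is nondecreasing from $0$ to $\pi$. The distance between the endpoints is $o(1)$ times the length, hence so is $\int\sin\vartheta\,ds$. Therefore the fold lies in a thin cone about $e_1$ outside $B_{\sqrt{|t|}}$. By Lemma \ref{L:sturm}, $x$ has exactly one critical point on it. The remaining claims follow from Step 1.
\end{proof}

\section{Analysis of the Flow Near a Tip}\label{S:tips}
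We discuss a tip with $\xi>0$, the other case being symmetric. Let $w(x,t)$, $0\leq x\leq\xi(t)$, be the difference of its two sheets. Define $\rho(t)>0$ by $\xi'=-1/\rho$. The fold shrinks to a point, so testing the area bound against the forms $\langle\psi(x),y\rangle\,dx$ gives
\begin{equation}\label{E:area}
\int_0^{\xi(t)}|w(x,t)|\,dx\leq C|t|.
\end{equation}

\begin{proposition}\label{P:reaper}
We have $\rho=o(\xi)$. For any $t_i\to0$, the folds rescaled by $1/\rho(t_i)$ about the tip at time $t_i$ subconverge smoothly, for nonpositive times, to a grim reaper moving along the $x$-axis.
\end{proposition}

\begin{proof}
By \eqref{E:convex} the fold, divided by $\xi$, tends to a doubled segment. So there is a least $r_i>0$ with $|w(\xi-r_i,t_i)|=r_i$, and $r_i=o(\xi)$. Rescale by $1/r_i$ about the tip.

By \eqref{E:convex}, any limit of time slices parametrized by arclength is a plane curve whose tangent turns monotonically through at most $\pi$. It is a line, a doubled ray, or the boundary of a convex domain containing no line. Call the last kind proper. When a limit is proper, no other part of the fold stays in a bounded set, because an excursion to infinity costs total curvature $\pi$. The limit at time $0$ is proper by the choice of $r_i$.

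By the area bound, the slices subconverge as currents to a family $C_t$, continuous in $t\leq0$. Suppose $C_{t'}$ is proper. Then the slices at any times tending to $t'$ converge to it as parametrized curves, since the other possibilities give sums of lines. Its tangent jumps by less than $\pi$ at each point. So by \eqref{E:convex} the flows are locally uniformly Lipschitz graphs for times near $t'$, and they converge smoothly.

Thus the set of proper times is open, and $C_t$ is a smooth convex flow on it. As $t$ decreases from $0$ the convex domains grow, by finite area in finite time, so they stay proper. The only noncompact convex ancient flows are lines and grim reapers \cite{BLT}. So $C_t$ is a grim reaper, its axis is given by \eqref{E:convex}, and $\rho(t_i)$ is comparable to $r_i$.
\end{proof}

It follows that
\begin{equation}\label{E:rho}
(\rho^2)'=o(1),\qquad d\rho/d\xi=o(1),\qquad\rho^2=o(|t|).
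\end{equation}
The grim reaper uses up the total curvature of the fold. So a sheet has slope at most $1/10$ wherever $x$ is at least $C_0\rho_j$ away from its tips. By \eqref{E:rho} it has this slope over the same $x$ at earlier times near $0$ as well. Hence the interior and analytic estimates apply with $r$ comparable to the distance to the nearest tip, for $r$ up to a fixed small $d_0$. In particular, with distances measured along the curve,
\begin{equation}\label{E:curv}
|\nabla_s^l\bk|\leq C_l+C_l\sum_j\big(\rho_j+\dist(\cdot,\text{tip}_j)\big)^{-1-l}.
\end{equation}

\begin{lemma}\label{L:liouville}
An ancient Jacobi field of bounded mass on a grim reaper in $\R^n$ is a constant multiple of $\bk$.
\end{lemma}

\begin{proof}
Measure $s$ from the tip, so that $k=1/\cosh s$. The components orthogonal to the plane, and the primitive from $-\infty$ of the component in the plane, are bounded ancient solutions of $f_t=f_{ss}+\tanh s\,f_s$.

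We argue as in \cite{KT}. Translate along points where $f_t$ approaches its supremum. By the strong maximum principle the limit has constant time derivative in the past, and this constant is zero because $f$ is bounded. The same applies to the infimum. So $f_t=0$ and $f_s$ is a multiple of $k$. The orthogonal components are integrable, hence zero.
\end{proof}

\section{Steady Tips}\label{S:steady}
From now on $N\to\infty$ along a sequence, $\nu=N\log N$, and we work at times with $e^{-N}\leq|t|\leq e^{-cN}$. Constants do not depend on $N$. Note that $e^{-c\nu}$ absorbs factors $e^{CN}$. We have $\partial_t(k^2ds)=Q\,ds$, where
\begin{equation}\label{E:Q}
Q=\langle\bk,Z_s\rangle,\qquad Z=2\nabla_s\bk+k^2\bt,\qquad Z_s=2\nabla_s^2\bk+k^2\bk.
\end{equation}

\begin{definition}
Let $g\geq\rho_1$, and put $\alpha=\nu/(\rho_1^2g)$. A tip is \emph{$(\rho_1,g)$-steady} on a time interval if a fixed hyperplane $\{x=\text{const}\}$, at distance comparable to $g$ from the tip and at least $g$ from the origin, cuts from the fold an arc $A$ around the tip such that:
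\begin{enumerate}
\item[(S1)] $\rho$ is comparable to $\rho_1$;
\item[(S2)] the tip is within arclength $C\rho_1$ of the midpoint of $A$;
\item[(S3)] $|\int_{A'}Q\,ds|\leq C\alpha+C(\rho_1+\dist(\partial A',\text{tip}))^{-3}$ for all subarcs $A'\subset A$.
\end{enumerate}
\end{definition}

The number $\alpha$ will bound the acceleration of the tip. By Proposition \ref{P:reaper}, a tip is always $(\rho,C\rho)$-steady for a time $\rho^2$. We need much longer intervals.

\begin{lemma}\label{L:steady}
There is $c_0>0$ such that the following holds for large $N$. Let $t_0<t_1$, $\xi_1=\xi(t_1)$ and $\rho_1=\rho(t_1)\geq e^{-2N}$. Suppose
\[t_1-t_0\leq g^2/\nu^4,\qquad4g\leq\xi_1\leq\xi(t_0)-4g,\]
and that at time $t_0$, over $|x-\xi_1|\leq3g$, both sheets satisfy
\begin{equation}\label{E:flat}
k\leq c_0/(\nu g),\qquad|w_x|\leq c_0\rho_1/g.
\end{equation}
Then the tip is $(\rho_1,g)$-steady while it moves from $\xi_1$ to $\xi_1-g/2$.
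\end{lemma}

\begin{proof}
At some time in $[t_0,t_1]$ we have $\rho\leq(t_1-t_0)/4g$. So $\rho\leq g/\nu^2$ throughout, by \eqref{E:rho}. Let $t_*$ maximize $\rho-\xi/\nu$ on $[t_0,t_1]$, and put
\[\bar\rho=\rho(t_*)\geq\rho_1,\qquad d=\nu\bar\rho\leq g/\nu.\]
Then $\xi(t_*)\leq\xi_1+d$. We follow the tip after $t_*$ as long as $\bar\rho/2\leq\rho\leq2\bar\rho$ and $\xi\geq\xi_1-g/2$. Let $t'$ be such a time, or an earlier one with $\xi(t')\leq\xi(t_*)+5d$. Then
\begin{equation}\label{E:past}
\rho(t)\leq\hat\rho+(\xi(t)-\xi(t'))/\nu\quad\text{for }t_0\leq t\leq t',\qquad\hat\rho:=6\bar\rho.
\end{equation}

{\bf Step 1: The sheets stay flat.} We claim that \eqref{E:flat} holds at $t'$, with $2c_0$ in place of $c_0$, for $\xi_1-2g\leq x\leq\xi(t')-d/2$. By \eqref{E:past}, for $R\geq d/8$ the tip was beyond $\xi(t')+8R$ until time $t'-CR^2/\nu$. At distance at least $R$ from the tips, both $u=k$ and $u=|w_x|^2$ satisfy $u_t\leq au_{xx}+Cu/R^2$, with $a\leq1$.

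Compare with the barrier $e^{\mu^2t}\cosh\mu x$, where $\mu=c\nu/R$. After a time $CR^2/\nu$, the supremum of $u$ within $R$ of $x$ is at most $e^{C/\nu}$ times its initial supremum within $2R$, plus $e^{-c\nu}$. Apply this for dyadic $R$, going back from $t'$. We reach $t_0$ after $O(N)$ steps, with $R=o(g)$. Since $N/\nu\to0$, the claim follows.

{\bf Step 2: Jacobi fields align at the tip.} Let the tip move a distance $5d$ starting at $t'$, so that $\rho\leq\hat\rho$. Put $z=\xi(t)-x$ on the part of the fold where $x\geq\xi_1-g$. Extend $z$ smoothly to the closed curve, constant in space outside the part where $x\geq\xi_1-2g$.

For a Jacobi field $V$, let $V_0$ be the Jacobi field which equals $V1_{\{z\leq d\}}$ at $t'$. Throughout this motion,
\begin{equation}\label{E:rest}
\int_{z\leq2d}|V-V_0|\leq\int_{d\leq z\leq20d}|V(t')|+e^{-c\nu}\|V(t')\|_1.
\end{equation}
Indeed, the part starting in $d\leq z\leq20d$ has nonincreasing mass. For the rest, use \eqref{E:L1} with a static weight which is constant for $x\geq\xi(t')-8d$ and decays at rate $c/\hat\rho$ beyond. The elapsed time is at most $5d\hat\rho$. In particular, by Step 1, $\bk-\bk_0$ has mass $o(1)$ on $\{z\leq2d\}$.

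We claim that there is a constant $\mu$, with $|\mu|\leq C\|V_0(t')\|_1$, such that
\begin{equation}\label{E:mix}
\|V_0-\mu\bk_0\|_1\leq e^{-c\nu}\|V_0(t')\|_1
\end{equation}
once the tip has moved $3d$. The argument follows the pattern of Harris's ergodic theorem. Let $\zeta$ be the distance moved, so $d\zeta=dt/\rho$. Fix a large $R_0$. Let $\omega$ be a nondecreasing function of $z$, equal to $1$ for $z\leq R_0\hat\rho$ and to $e^{z/(R_0\hat\rho)}$ for $z\geq2R_0\hat\rho$. Put $\|U\|_\omega=\int|U|\omega$. By \eqref{E:L1} and \eqref{E:curv}, every Jacobi field $U$ satisfies
\begin{equation}\label{E:lyap}
\hat\rho\,\frac d{d\zeta}\|U\|_\omega\leq-\frac1{2R_0}\|U\|_\omega+C\|U\|_1.
\end{equation}
So for $\zeta\geq2d$ we have $\|V_0\|_\omega\leq C\|V_0(t')\|_1$ and $\|\bk_0\|_\omega\leq C$.

Suppose $\|U\|_\omega\leq1$ at such a time. Take $f$ convex, with $f=0$ on $[0,R]$, $f'=1$ on $[2R,\infty)$ and $f''\leq2/R$. Using $\phi=\rho f(z/\rho)$ in \eqref{E:L1}, together with \eqref{E:rho}, gives
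\[\frac d{d\zeta}\int|U|\phi\leq-\int_{z\geq2R\rho}|U|+\Big(\frac CR+o(1)R\Big)\|U\|_1.\]
The same holds for $\bk_0$, and both integrals on the left start below $C\hat\rho$. Given $\eta>0$, choose $R$ and then $M$ large. At some time in the second half of the next stretch of length $M\hat\rho$, both $U$ and $\bk_0$ have mass less than $\eta$ on $\{z\geq2R\rho\}$. On $\{z\leq2R\rho\}$ the field $U$ is then $\eta$-close in mass to a bounded multiple of $\bk$. This follows by compactness from Proposition \ref{P:reaper} and Lemma \ref{L:liouville}.

Thus $\|U-\mu'\bk_0\|_1\leq C\eta$ for some $|\mu'|\leq C$. If $\eta$ is small and $M$ is large, \eqref{E:lyap} gives $\|U-\mu'\bk_0\|_\omega\leq1/2$ after a further distance $M\hat\rho$. Repeating this $\lfloor d/(2M\hat\rho)\rfloor$ times proves \eqref{E:mix}.

{\bf Step 3: The tip almost translates.} Let $e$ be the unit tangent of one sheet at $z=d$ and time $t'$, and take $V=e^\perp$. Then $\|V_0(t')\|_1\leq Cd$. By Step 1, $|V(t')|\leq Cc_0\bar\rho/g$ for $d\leq z\leq20d$. So \eqref{E:rest} and \eqref{E:mix} give, for $3d\leq\zeta\leq5d$,
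\begin{equation}\label{E:translator}
\int_{z\leq2d}|e^\perp-\mu\bk|\leq\varepsilon\bar\rho,\qquad\varepsilon=Cc_0d/g.
\end{equation}
Every time after $t_*$ is covered by a suitable choice of $t'$.

Interior estimates at scale $\bar\rho$ give $|e^\perp-\mu\bk|\leq C\varepsilon$ near the tip. There $\max|e^\perp|=1$, so $|\mu|\max k=1+O(\varepsilon)$. Hence $\max k$ changes by a factor $1+O(\varepsilon)$ over each distance $d$, and by at most $e^{Cc_0}$ over a distance $g$. Also $\rho\max k=1+o(1)$. So for small $c_0$ the bounds $\bar\rho/2<\rho<2\bar\rho$ persist until $\xi=\xi_1-g/2$. This proves (S1).

Cut the fold at $x=\xi_1-g$. Since $|\mu|$ is comparable to $\bar\rho$, we have $\int_{z\leq2d}|e^\perp|\leq C\bar\rho$. So the lengths of the two legs up to $z=d$ differ by at most $C\bar\rho$. Beyond that they differ by at most $\int|w_x|\leq C\bar\rho$. This is (S2).

Step 1 and interior estimates give $|Z|\leq C/(g\bar\rho)$ at $z=d$. By \eqref{E:Q} and \eqref{E:translator},
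\[\int_{z\leq d}Q=\frac1\mu\int_{z\leq d}\langle e,Z\rangle_s+O(\varepsilon\bar\rho^{-3})=O(\alpha).\]
For $z\geq d$ we have $|Q|\leq C/(gz^3)$, whose integral is $O(\alpha)$. Together with \eqref{E:curv} this gives (S3).
\end{proof}

\begin{corollary}\label{C:window}
For each $K$ there is $K'$ as follows. Let $J\subset[-\tau,-\tau/2]$ be an interval with $|J|\geq N^{-K}\tau$, during which a tip moves at most $h$, where $h\geq\sqrt\tau$. Then the tip is steady on a subinterval of length at least $N^{-K'}\tau$, with
\[1/\rho_1\leq N^{K'}h/\tau,\qquad\alpha\leq N^{K'}h/\tau^2.\]
\end{corollary}

\begin{proof}
Let $t_0$ be the first time of $J$. On the middle third of $J$, both $\log\xi$ and $\log(\xi(t_0)-\xi)$ vary by $O(N)$. So it contains a time $t_1$ with
\[1/\rho_1\leq CNg_0/|J|,\qquad g_0:=\min\{\xi_1,\xi(t_0)-\xi_1\}\leq h.\]
Put $g=N^{-K-6}g_0$. If $g^2<\nu^4\tau$, then $\rho_1\geq N^{-K''}\sqrt\tau$ for some $K''$ depending on $K$, and steadiness for a time $\rho_1^2$ suffices.

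Otherwise apply (H2), with $M=CN$, to a primitive of $w(\cdot,t_0)$, using \eqref{E:area}. Within $cg_0$ of $\xi_1$ we get $|w_x|\leq CN^4\tau/g_0^2$, and also $k\leq C/g_0$. So Lemma \ref{L:steady} gives steadiness for a time $c\rho_1g$, with the required bounds.
\end{proof}

\section{Propagation of Smallness}\label{S:carleman}
A positive bounded quantity is \emph{tame} if it is at least $N^{-K}$ for some fixed $K$. It is \emph{negligible} if it is eventually less than $N^{-K}$ for every $K$. After passing to a subsequence, one of the two holds.

In this section the functions and their derivatives are bounded by $e^{CN}$, and the exponents of smallness are much larger than $N$. So by interpolation we may pass between $L^2$ and $C^2$ smallness, changing only constants in the exponents.

Let $u(s,t)$ have compact support, and put $v=e^\varphi u$ and $\beta=2\varphi_s-b$. Then
\begin{multline}\label{E:carleman}
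\iint e^{2\varphi}\big|u_t-u_{ss}-bu_s-\tfrac12b_su\big|^2\geq\iint2\beta_s|v_s|^2\\
+\iint\big(\beta^2\varphi_{ss}+2\beta\varphi_{st}+\varphi_{tt}-(b_t+\beta b_s)\varphi_s-\tfrac12\beta_{sss}\big)|v|^2.
\end{multline}
Indeed, the left side is the squared norm of the sum of $v_t+\beta v_s+\frac12\beta_sv$ and $-v_{ss}-(\varphi_t+\varphi_s^2-b\varphi_s)v$. The right side is twice their inner product.

We first go backward in time on a sheet. The weights are those of Escauriaza \cite{E} and Escauriaza-Seregin-\v Sver\'ak \cite{ESS}. What matters in (2) is that the power of $h$ is less than $3/2$.

\begin{lemma}\label{L:back}
Let $h\leq\ell/20$ be tame, $\ell\leq d_0$, and $e^{-N}\leq\tau\leq e^{-cN}$. Suppose that, after a translation in $x$, two sheets have slope at most $1/10$ over $[-2\ell,-h]$ for $t\leq t'$, where $t'\leq0$. Suppose their difference satisfies $|w(\cdot,t')|\leq e^{-\ell^2/\tau}$ there. Then:
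\begin{enumerate}
\item $|w|\leq e^{-c\ell^2/\tau}$ for $|x+\ell|\leq c\ell$ and $t'-2\tau\leq t\leq t'$;
\item $|w|\leq\exp(-c\ell^{3/4}h^{5/4}/\tau)$ for $-\ell\leq x\leq-10h$ and $t'-\tau\leq t\leq t'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale to $\ell=1$. In both parts we cut $w$ off in a time layer of thickness $e^{-1/\tau}$ before $t'$. The resulting error has squared $L^2$ norm at most $e^{CN-1/\tau}$.

(1) Let $s$ be arclength on one sheet, measured from $x=-1$. By \eqref{E:w}, $|w_t-w_{ss}|\leq C|w_s|$ for $|s|\leq1/2$. Put $\sigma=t'+\tau-t$, $z=s/\sqrt\sigma$ and $\vartheta=-\log\sigma$. Then $\sigma(\partial_t-\partial_s^2)=\partial_\vartheta-\mathcal L$, where $\mathcal L=\partial_z^2-\frac z2\partial_z$ has spectrum $\{0,-\frac12,-1,\dots\}$. For $M\geq1$ in $\frac14+\frac12\mathbb Z$, expansion in Hermite polynomials and the Fourier transform in $\vartheta$ give
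\[\|\sigma^{-M}u\|+M^{-1/2}\|\sigma^{-M}u_z\|\leq C\|\sigma^{-M}(\partial_\vartheta-\mathcal L)u\|\]
in $L^2(e^{-z^2/4}dz\,d\vartheta)$. Let $u$ be $w$, cut off also in $\frac14\leq|s|\leq\frac12$ and in $6\tau\leq\sigma\leq8\tau$. Take $M$ close to $c_1/\tau$ with $c_1$ small, so that the first order term is absorbed. On $\{\sigma\leq3\tau,\ |s|\leq c_2\}$ we obtain
\[\iint|w|^2\leq e^{CN+c_2^2/(4\tau)}\big(2^{-2M}+3^{2M}e^{-1/(512\tau)}\big).\]
Now choose $c_2$ small.

(2) Let $s$ be $2h$ plus arclength measured leftward from $x=-2h$. Then $|w_t-w_{ss}|\leq C|w_s|/h$. Use \eqref{E:carleman} for $t\geq t'-2\tau$, with $b=0$ and
\[\varphi=\big(\tau^{-1/2}+c_3(t-t'+2\tau)/\tau^2\big)s^{5/4}.\]
Here $\varphi_s\varphi_{st}\geq0$, $\varphi_{tt}=0$ and $\varphi_{ss}\geq c\tau^{-1/2}$. So the right side controls $\iint\varphi_{ss}(|v_s|^2+\varphi_s^2|v|^2)$, which absorbs the first order term.

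We cut off in three more places. The cutoff near $x=-1$ gives a bounded error by (1), if $c_3$ is small. In an initial time layer of thickness $\tau^{3/2}$ we have $\varphi\leq C\tau^{-1/2}$. In $2h\leq s\leq3h$ we have $\varphi\leq9c_3h^{5/4}/\tau$. On the region in (2) we have $\varphi\geq17c_3h^{5/4}/\tau$, and the estimate follows.
\end{proof}

Next we go sideways through the tips. Let $X(s,t)$ and $\tilde X(s,t)$, $s\geq0$, parametrize by arclength parts of two arcs as in Proposition \ref{P:zigzag}, with the same axis. They start on a fixed hyperplane $\{x=\text{const}\}$, at arclength at least $h$ from every tip. Let $H\geq2$ be a constant and let $h$ be tame.

\begin{lemma}\label{L:cross}
Suppose that during a time interval $J$ the first few tips met by $X$ and by $\tilde X$ are steady, with $g_j=o(h)$, $1/\rho_j\leq\lambda$ and $\alpha_j\leq\alpha$, where $1/h\leq\lambda$. Suppose all later tips stay beyond $s=3Hh$. There is $C$ such that if
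\[C\big(\lambda+h/|J|+\sqrt{h\alpha}\big)\leq\Lambda\leq e^{2N},\qquad\Lambda h\geq N^2,\]
and $|X-\tilde X|_{C^2}\leq e^{-C\Lambda h}$ on $[0,h]$ throughout $J$, then $|X-\tilde X|_{C^1}\leq e^{-\Lambda h/C}$ on $[0,Hh]$ at the midpoint $t_c$ of $J$.
\end{lemma}

\begin{proof}
We have $X_t=X_{ss}+bX_s$, where $b_s=k^2$ and $b=-x_{ss}/x_s$ at $s=0$. Hence $\bt_t=\bt_{ss}+b\bt_s+k^2\bt$. With $\bar k=k+\tilde k$, the difference $u=\bt-\tilde\bt$ satisfies
\begin{equation}\label{E:u}
|u_t-u_{ss}-bu_s|\leq\bar k|u_s|+\bar k^2|u|+\bar k\Big(|b-\tilde b|(0,t)+\int_0^s\bar k|u_s|\Big).
\end{equation}

Let $\sigma_j(t)$ be the parameter of the midpoint of the arc $A_j$ of a steady tip on either curve. Here $\rho_j$ denotes the constant in (S1). Put
\[m=h^{-2}+\sum_j\big(\rho_j^2+(s-\sigma_j)^2\big)^{-1}.\]
By \eqref{E:curv}, (S1) and (S2), on $[0,2Hh]$ we have $\bar k^2\leq Cm$, $|b|\leq C\lambda$ and $|b_{sss}|\leq C\lambda^2m$.

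In these coordinates $(k^2)_t=Q+(bk^2)_s$, so $b_t=\int_0^sQ+bk^2+O(h^{-3})$. Outside the arcs $A_j$ the integral of $|Q|$ is at most $C(h^{-3}+\sum g_j^{-3})$, and $g_j^{-3}\leq\alpha$. The endpoints $s_\pm$ of $A_j$ satisfy $s_\pm'=-b-x_{ss}/x_s$, so $s_\pm''=-\int_0^{s_\pm}Q+O(g_j^{-3})$. Thus (S3) gives
\[|b_t|\leq C(\lambda m+\alpha),\qquad|\sigma_j'|\leq C\lambda,\qquad|\sigma_j''|\leq C\alpha.\]

Define $\chi_j$ by $\chi_j''(z)=(\rho_j^2+z^2)^{-1}$ and $\chi_j(0)=\chi_j'(0)=0$, so that $|\chi_j'|\leq2\lambda$. Take
\[\varphi=\Lambda h\Big(\big(3H-\tfrac sh\big)^2-200H^2\frac{(t-t_c)^2}{|J|^2}\Big)+C_1\sum_j\chi_j(s-\sigma_j(t)).\]
We choose $C_1$ large, and then $C$ much larger. Both $-\varphi_s$ and $-\beta$ are comparable to $\Lambda$, and $\varphi_{ss}\geq c(\Lambda/h+C_1m)$. So $\beta^2\varphi_{ss}\geq c(\Lambda^3/h+C_1\Lambda^2m)$. Up to a constant independent of $C_1$, the other coefficients of $|v|^2$ in \eqref{E:carleman} are bounded by
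\[\Lambda^2m+C_1\Lambda\lambda m+\Lambda\alpha+\Lambda h/|J|^2.\]
Hence the right side of \eqref{E:carleman} is at least $cC_1\iint m(|v_s|^2+\Lambda^2|v|^2)$.

Apply this to $u$, cut off monotonically in $s\leq h$, in $\frac32Hh\leq s\leq2Hh$, and in the outer quarters of $J$. The term $\frac12b_su$ and the local terms in \eqref{E:u} are absorbed. So is the integral term: since $\varphi_s\leq-c\Lambda$, Young's inequality gains a factor $C\lambda/\Lambda$ in it.

The errors from $s\leq h$ are controlled by the hypothesis. Where the other cutoffs act, $\varphi$ is smaller by at least $\Lambda h$ than it is for $s\leq Hh$ and $|t-t_c|\leq c|J|$. So $|u|\leq e^{-c\Lambda h}$ on the latter set. Integrating in $s$ finishes the proof.
\end{proof}

\section{Proof of Main Theorem \ref{T:main}}\label{S:proof}
Suppose two limit curves agree on $(s_0-\epsilon,s_0]$. Translate so that $T=0$ and their common point at $s_0$ is the origin. Proposition \ref{P:zigzag} gives two oriented arcs, which we call \emph{branches}. They have the same axis, and we may assume that their first sheets coincide at time $0$ over $[-3d_0,0)$.

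Let $q$ now be the total number of tips on both branches. We choose the sequence $N$ so that each tip is of one of two kinds:
\begin{itemize}
\item \emph{far}: $|\xi_j|$ is tame when $\log(1/|t|)=N$;
\item \emph{near}: $|\xi_j|$ is negligible when $\log(1/|t|)=4^{-q}N$.
\end{itemize}
To do so, take any $N_0\to\infty$ and consider $N_l=4^{-ql}N_0$ for $0\leq l\leq q+1$. Along a subsequence, the set of tips which are tame at $N_l$ is defined and increases with $l$. So it is the same for two consecutive values of $l$.

\begin{definition}
A sheet of one branch and a sheet of the other are \emph{in contact} at time $t$ if they are traversed in the same $x$-direction and, for some tame $\eta$, differ by at most $e^{-\eta/|t|}$ over an interval of tame length.
\end{definition}

By Lemma \ref{L:back}(1) with $t'=0$, the first sheets are in contact at $t=-e^{-N}$.

\begin{proposition}\label{P:step}
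Suppose two sheets, not both last on their branches, are in contact when $\log(1/|t|)=N'$, where $4^{1-q}N\leq N'\leq N$. Then, along a subsequence, two sheets further along the branches are in contact at a time with $N'/4\leq\log(1/|t|)\leq N'$. At least one more tip has been passed.
\end{proposition}

\begin{proof}
Say the sheets are traversed from left to right. Let $\xi(t)$ be the smallest abscissa of the one or two tips at which they end. By Lemma \ref{L:back}(1) they are in contact, uniformly, whenever $\log(1/|t|)\in[N'/4,N'/2]$. Put $H=100(q+1)$.

{\bf Step 1: Choice of time and scales.} We find a time $t_*=-\tau$ and tame $h,\ell$ with the following properties. For each fixed $K$, both $t_*$ and $t^*=N^{-K}t_*$ lie in the range above,
\begin{equation}\label{E:slow}
\xi(t_*)-\xi(t^*)\leq h,
\end{equation}
and both sheets extend to $\xi(t^*)-3\ell$.

Suppose first that $\xi$ is tame. Divide $[N'/4,N'/2]$ into about $\log^2N$ pieces of equal length $\mu$. On one piece $\xi$ varies by a factor $1+o(1)$. Let $t_2<t_m<t_1$ correspond to its beginning, middle and end, and let $x_2>x_m>x_1$ be the values of $\xi$.

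\emph{Case A: $\xi$ is negligible, or $x_2-x_m$ is negligible.} Take $\log(1/\tau)=N'/4$ or $t_*=t_2$, respectively. Take $\ell$ to be a small fraction of the length of the contact interval. Then \eqref{E:slow} holds for any tame $h$. We take $Nh$ smaller than $|\xi_j|$ for all far tips, and $\ell/h$ larger than a power of $N$ fixed in Step 2.

\emph{Case B: $x_2-x_m\geq N^{-K_1/4}$ for some $K_1$.} Let $\Theta(x)$ be the value of $|t|$ when $\xi(t)=x$. Put $\mu'=\mu/(K_1\log N)$, which is comparable to $N/\log^3N$. Let $x_*=\xi(t_*)$ maximize
\[\log\Theta(x)+\mu'\log(x_2-x)\quad\text{on }[x_1,x_2).\]
Put $r=x_2-x_*$. Comparison with $x_m$ shows that $r$ is tame and that $\tau\geq e^{\mu/4}|t_1|$. Take
\[h=r\log^5N/N,\qquad\ell=x_*/4\geq r.\]
Since $\mu'\log(1+h/r)\geq c\log^2N$, maximality gives \eqref{E:slow}. It also gives
\begin{equation}\label{E:growth}
\Theta(x)\leq\tau e^{2\mu'(x-x_*)/r}\quad\text{for }x_*\leq x\leq x_*+r/2.
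\end{equation}

{\bf Step 2: A common steady interval.} Start $X$ and $\tilde X$ on the two sheets at $x=\xi(t^*)-12h$. On one half of $[t_*,t_*/2]$, the trailing one of the two next tips, if there is one, stays on one side of $\xi(t_*)+4Hh$. We restrict to that half.

If $\xi$ is negligible, call \emph{active} the near tips which each branch meets before its next far tip. Otherwise call active those of the two next tips which lie to the left of $\xi(t_*)+4Hh$. Active tips move at most $5Hh$, and all later tips stay beyond $s=3Hh$. We claim that the active tips are steady on a common interval $J$, with
\begin{equation}\label{E:slack}
\lambda+h/|J|+\sqrt{h\alpha}=o\big((\ell/h)^{3/4}h/\tau\big).
\end{equation}

In Case A, apply Corollary \ref{C:window} to the active tips in turn. The left side of \eqref{E:slack} is at most $N^{K'}h/\tau$, with $K'$ depending only on $q$. We require $(\ell/h)^{3/4}\geq N^{K'+1}$.

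In Case B we only know that $\ell/h\geq N/\log^5N$, so we must lose less. Let $w_j$ be the difference of the two sheets of an active fold, and let $W=w_j(\cdot,t_2)$. Consider $t\in[t_2,t_1]$ and $x$ at tame distance from $0$ and from the tip. There, each derivative of $w_j$ is bounded by a power of $N$. Interpolating with \eqref{E:area} and using \eqref{E:w} gives $|\partial_tw_j|\leq|t_2|^{4/5}$. Since $\mu=o(N)$,
\[|w_j(x,t)-W(x)|\leq|t_2|^{9/5}\leq|t_1|.\]
So by \eqref{E:area} the primitive $P(x)=\int_{x_*-r}^xW$ satisfies
\begin{equation}\label{E:P}
|P(x)|\leq C|t|\quad\text{if }x_*-r\leq x\leq\xi_j(t)-r/N^2.
\end{equation}

Now $P$ is holomorphic and bounded by $1$ on the disc of radius $cr$ about $x_*$. So $\log|P/\tau|\leq CN$ there. By \eqref{E:P}, \eqref{E:growth} and $\xi_j\geq\xi$, we have $\log|P/\tau|\leq C+2\mu'|x-x_*|/r$ on the real diameter. The Poisson formula for the two half discs gives
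\[\log|P/\tau|\leq C+C\frac hr\Big(N+\mu'\log\frac rh\Big)\leq C\log^5N\]
within $20Hh$ of $x_*$. Apply (H2) and \eqref{E:P} with $M=C\log^5N$. For each time $t$ under consideration,
\[|W'|\leq CM^4\tau/h^2\quad\text{within }h/(2M^2)\text{ of }\xi_j(t).\]
Also $k\leq C/r$ there at time $t_2$.

Any subinterval of length $\tau_0\geq\tau/\log^CN$ contains in its first half a time with $\rho\geq c\tau_0/h$. At that time Lemma \ref{L:steady} applies, with $t_0=t_2$ and $g=h/\log^{C'}N$ for a large $C'$. We do this for each of the at most two active tips in turn. Up to powers of $\log N$, we get $|J|\geq\tau$, $\lambda\leq h/\tau$ and $\alpha\leq Nh/\tau^2$. So the left side of \eqref{E:slack} is at most $N^{2/3}h/\tau$, which proves the claim.

{\bf Step 3: Crossing.} The two sheets are in contact at $t^*$. By $O(\log N)$ applications of (H1), at that time they differ by at most $\exp(-N^{-K_0}/|t^*|)$ over $[\xi(t^*)-2\ell,\xi(t^*)-h]$. Here $K_0$ does not depend on $K$, so we may fix $K>K_0$. Lemma \ref{L:back}(2) then gives
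\[|X-\tilde X|_{C^2}\leq\exp(-c\ell^{3/4}h^{5/4}/\tau)\quad\text{on }[0,h],\text{ throughout }J.\]
By \eqref{E:slack}, Lemma \ref{L:cross} applies with $\Lambda=c'(\ell/h)^{3/4}h/\tau$. So at the midpoint of $J$, for a tame $\eta$,
\begin{equation}\label{E:close}
|X-\tilde X|_{C^1}\leq e^{-\eta/\tau}\quad\text{on }[0,Hh].
\end{equation}
By \eqref{E:slow} one branch meets a tip before $s=20h$. Some subinterval of $[50h,Hh]$ of length $4h$ contains no tip of either branch. Its middle half gives the new contact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Suppose $\gamma_T$ has a hair at $s_0$. Take as branches the arc $I$ with its two orientations. Applying Proposition \ref{P:step} at most $q$ times, we pass from a contact of the first sheets to a contact of the last sheets.

The two sheets of a contact are distinct sheets of $I$, since the two orientations traverse a single sheet in opposite directions. Their order along $I$ is reversed between the first contact and the last. So it is reversed in one application of Proposition \ref{P:step}. In that application $\tilde X(s)=X(S-s)$, where $S$ is the length between the starting points, and the reversal forces $S/2\leq Hh$. But $\tilde X_s(S/2)=-X_s(S/2)$, which contradicts \eqref{E:close}.
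\end{proof}

\begin{proof}[Proof of Theorem \ref{T:uc}]
Suppose a maximal interval of agreement has an endpoint $s_0$. Reversing orientations if necessary, we may take it to be the right endpoint. By Proposition \ref{P:step}, the last sheets of the two branches are in contact at a sequence of times $t\to0$.

By $O(\log N)$ applications of (H1), at these times they differ by at most $\exp(-N^{-K}/|t|)$ over a fixed interval on the outgoing side. This tends to zero, so the outgoing arcs of the limit curves agree over that interval. By analyticity they agree all the way back to $s_0$, contradicting maximality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:main}]
Suppose two short compact regular arcs of $\gamma_T$ have infinitely many common points. By analyticity, $\gamma_T(s)=\gamma_T(c\pm s)$ on an interval for some $c$. By Theorem \ref{T:uc} this holds on $\R$. The minus sign would give a hair at $c/2$, so $c$ is a period. Hence $\gamma_T$, modulo its least period, is injective outside a countable set. In particular the mass of $\gamma_T$ as a current equals its length. An arc or a tree supports no nonzero cycle, so (1) follows.

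For $t'<T$, the projections of the ramps to $\R^n$ converge smoothly to $\gamma(\cdot,t')$ as $\epsilon\to0$. Between $t'$ and $t>T$ they sweep out area at most $C(t-t')$, uniformly in $\epsilon$. So as $\epsilon\to0$ and $t\downarrow T$ they converge to $\gamma_T$ as currents. Lower semicontinuity of mass gives one inequality in (2), and monotonicity of length gives the other.
\end{proof}

\begin{thebibliography}{CSSZ}
\bibitem[AL]{AL} U. Abresch and J. Langer, \emph{The normalized curve shortening flow and homothetic solutions}, J. Differential Geom. 23 (1986).
\bibitem[Al]{Al} S. Altschuler, \emph{Singularities of the curve shrinking flow for space curves}, J. Differential Geom. 34 (1991).
\bibitem[AG]{AG} S. Altschuler and M. Grayson, \emph{Shortening space curves and flow through singularities}, J. Differential Geom. 35 (1992).
\bibitem[An1]{A1} S. Angenent, \emph{The zero set of a solution of a parabolic equation}, J. Reine Angew. Math. 390 (1988).
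\bibitem[An2]{A2} S. Angenent, \emph{Parabolic equations for curves on surfaces II}, Ann. of Math. 133 (1991).
\bibitem[BLT]{BLT} T. Bourni, M. Langford and G. Tinaglia, \emph{Convex ancient solutions to curve shortening flow}, Calc. Var. Partial Differential Equations 59 (2020).
\bibitem[CSSZ]{CSSZ} K. Choi, D.-H. Seo, W.-B. Su and K.-W. Zhao, \emph{Uniqueness of tangent flows at infinity for finite-entropy shortening curves}, arXiv:2405.10664.
\bibitem[CM]{CM} T. Colding and W. Minicozzi, \emph{Generic mean curvature flow I; generic singularities}, Ann. of Math. 175 (2012).
\bibitem[E]{E} L. Escauriaza, \emph{Carleman inequalities and the heat operator}, Duke Math. J. 104 (2000).
\bibitem[ES\v S]{ESS} L. Escauriaza, G. Seregin and V. \v Sver\'ak, \emph{Backward uniqueness for the heat operator in a half-space}, St. Petersburg Math. J. 15 (2004).
\bibitem[F]{F} A. Friedman, \emph{On the regularity of the solutions of nonlinear elliptic and parabolic systems of partial differential equations}, J. Math. Mech. 7 (1958).
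\bibitem[GH]{GH} M. Gage and R. Hamilton, \emph{The heat equation shrinking convex plane curves}, J. Differential Geom. 23 (1986).
\bibitem[G1]{G1} M. Grayson, \emph{The heat equation shrinks embedded plane curves to round points}, J. Differential Geom. 26 (1987).
\bibitem[G2]{G2} M. Grayson, \emph{The shape of a figure-eight under the curve shortening flow}, Invent. Math. 96 (1989).
\bibitem[H]{H} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).
\bibitem[I]{I} T. Ilmanen (in collaboration with J. H\"attenschweiler), \emph{Curvature flow of curves in $\R^n$}, notes of a lecture at MSRI, May 2, 2016.
\bibitem[KT]{KT} A. Kor\'anyi and J. C. Taylor, \emph{Minimal solutions of the heat equation and uniqueness of the positive Cauchy problem on homogeneous spaces}, Proc. Amer. Math. Soc. 94 (1985).
\b
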